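# Absolutely continuous Koopman spectra and the spectral multiplicity problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which unitary operators with absolutely continuous spectrum are Koopman operators of probability preserving transformations. They are exactly those that are unitarily equivalent to their inverse and whose spectrum is the whole circle. If the maximal multiplicity is $k<\infty$, the transformation can be taken of rank $k$. In particular, there is a rank-one probability preserving transformation with simple Lebesgue spectrum, there are transformations whose spectrum is absolutely continuous but not Lebesgue, and every nonempty subset of $\mathbb N\cup\{\infty\}$ is the set of spectral multiplicities of a mixing transformation.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$. For $\xi\in\mathbb T$, let $|\xi|$ be its distance to $0$. Transformations are invertible and act on standard measure spaces. For a probability preserving $T$, the Koopman operator $U_Tf=f\circ T$ is considered on the space $L^2_0$ of functions with mean zero. We say that $T$ has *rank at most $k$* if there is a sequence of castles, each made of $k$ Rokhlin towers, whose levels approximate every measurable set [F], [D1, Definition 3.1].

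A unitary operator with absolutely continuous spectrum on a separable Hilbert space is equivalent to multiplication by $e(\xi)$ on $\bigoplus_{j\ge1}L^2(\{M\ge j\},d\xi)$. The *multiplicity function* $M:\mathbb T\to\{0,1,2,\dots,\infty\}$ is unique up to null sets.

A measurable set $E$ is *essentially dense* if it meets every nonempty open set in positive measure, and *symmetric* if $E=-E$.

### Results

**Theorem A.** *Let $M:\mathbb T\to\{0,1,2,\dots,\infty\}$ be measurable and not a.e. zero. There is a probability preserving transformation $T$ such that $U_T$ has absolutely continuous spectrum with multiplicity function $M$ if and only if*

1. *$M(-\xi)=M(\xi)$ a.e., and*
2. *the set $\{M\ge1\}$ is essentially dense.*

*If $k=\operatorname{ess\,sup}M$ is finite, $T$ can be chosen of rank exactly $k$.*

**Theorem B.** *Let $\Gamma$ be $\mathbb Z$ or $\mathbb R$, and let $E$ be a symmetric essentially dense subset of the dual group $\widehat\Gamma$. There is a probability preserving rank-one action of $\Gamma$ whose spectrum on $L^2_0$ is simple, with maximal spectral type $1_E\,d\xi$. There is also an ergodic conservative infinite measure preserving rank-one action with this spectrum on $L^2$.*

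**Corollary.**

1. *Every nonempty subset of $\mathbb N\cup\{\infty\}$ is the set of essential spectral multiplicities of a mixing probability preserving transformation.*
2. *There is a rank-one probability preserving transformation with simple Lebesgue spectrum.*
3. *There is a rank-one probability preserving transformation whose maximal spectral type is absolutely continuous but not equivalent to Lebesgue measure.*
4. *There is a mixing transformation for which the second measure in the spectral sequence is nonzero and does not have full support.*

*Proof.* Apply Theorem A. Absolutely continuous spectrum implies mixing by the Riemann–Lebesgue lemma. For (1), take an even $M$ that assumes exactly the prescribed values, each on a set of positive measure. For (2), take $M\equiv1$. For (3), take the indicator of a symmetric dense open set of measure less than $1$. For (4), take $M=1+1_{\{|\xi|<1/4\}}$. ∎

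Both theorems rest on a statement about polynomials with coefficients $0$ and $1$. For a finite set $C$, put
$$P_C(\xi)=|C|^{-1/2}\sum_{c\in C}e(-c\xi).$$

**Theorem C.** *For every $\varepsilon\in(0,1/4)$ there is $h_*(\varepsilon)$ with the following property. Let $h\ge h_*(\varepsilon)$ be an integer, let $E\subset\mathbb T$ be symmetric and essentially dense, and let $\delta>0$. Put $W=\{\xi\in\mathbb T:|\xi|\ge\varepsilon\}$. Then for arbitrarily large integers $L$ there is a set $C\subset\mathbb Z$ such that*

- *(a) the intervals $[c,c+h)$, $c\in C$, are disjoint subsets of $[0,L)$, and $h|C|\ge(1-\varepsilon)L$;*
- *(b) $\int_{W\setminus E}|P_C|^2<\delta$;*
- *(c) $\int_{W\cap E}(1-\varepsilon-|P_C|^2)_+<\delta$.*

Taking $E=\mathbb T$ and $\delta=\varepsilon$ gives $\|P_C\|_1\ge1-4\varepsilon$, while $\|P_C\|_2=1$. So $L^1$-flat polynomials with coefficients $0,1$ exist. This answers a question of Bourgain [B].

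### Previous results

*Multiplicities.* Part (1) of the Corollary solves the spectral multiplicity problem, which is (Pr1) in Danilenko's survey [D2]. Theorem A solves the absolutely continuous case of the realization problem (Pr2) stated there. To my knowledge, the sets previously realized by ergodic probability preserving transformations were:

- all sets containing $1$ (Kwiatkowski and Lemańczyk);
- all sets containing $2$ (Katok and Lemańczyk, Danilenko);
- singletons (Ageev, and independently Ryzhikov for $\{2\}$);
- the sets $n\cdot A$ with $1\in A$ (Danilenko);
- subsemigroups and some other special families.

Arbitrary sets had been realized only in infinite measure, by Danilenko and Ryzhikov. See [D2] for references.

*Simple Lebesgue spectrum.* A 2026 preprint of OpenAI [O2] on Banach's problem gives a diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum. This is the case $M\equiv1$ of Theorem A without the assertion on rank. For rank-one probability preserving transformations, the known results establish singular spectrum in various classes, for example [B], [KR]. Prikhod'ko [P] treats the case $\Gamma=E=\mathbb R$ of Theorem B. A preprint of el Abdalaoui [A1] announces $L^1$-flat $0,1$ polynomials and a conservative map with simple Lebesgue spectrum, by a different method.

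*Other spectra.* Parts (3) and (4) of the Corollary answer two questions listed as open in [KL, §3], the second due to Katok. For singular measures, symmetry and full support are known to be insufficient for realization [KL, §3]. We prove nothing about that case.

### Method

We use the $(C,F)$ form of the rank-one construction from [D1], where applications to spectral theory were anticipated. Its spectral measures are generalized Riesz products $\prod|P_{C_n}|^2$ [B], [CN]. We take the visit times of a torus rotation to the base of a Rokhlin tower. On average over the rotation, these have almost flat spectrum (§5). Reweighting the rotations moves the average into $E$ (§4). The central step (§3) realizes such an average, in $L^1$, by a single finite sequence.

I credit the scheme behind §3 to OpenAI's work on flat $\pm1$ polynomials [O1]. That scheme samples a function on a torus along quadratic phases, tunes widths by products of linear forms, and separates frequencies by a hypergraph matching. My account of [O1] and [O2] rests on recollection and on [A2], and no result of either is used. Apart from standard analysis and ergodic theory, the only external input is Theorem 2.1.

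## 2. Three tools

Suppose the edges of a finite hypergraph carry nonnegative weights. The *load* of a set of vertices is the total weight of the edges containing it. The weights form a *fractional matching* if every vertex has load at most $1$.

**Theorem 2.1** (Kahn's form of the Frankl–Rödl–Pippenger theorem [K, Theorem 1.2]). *For all $s\ge1$ and $\varepsilon>0$ there is $\alpha>0$ with the following property. Suppose that all edges have at most $s$ vertices, and that there is a fractional matching of total weight $t$ in which every pair of distinct vertices has load less than $\alpha$. Then there are at least $(1-\varepsilon)t$ pairwise disjoint edges.*

For real $\lambda\ne0$, let $I(\lambda)$ be the open interval with endpoints $0$ and $\lambda$.

**Lemma 2.2.** *Fix $0<|\lambda|\le1/4$ and put*
$$\Psi_{N,\lambda}(\eta)=N^{-1/2}\sum_{z=0}^{N-1}e\Big(\frac{\lambda z^2}{2N}-z\eta\Big).$$
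*Then $\sup_N\|\Psi_{N,\lambda}\|_\infty<\infty$, and $|\Psi_{N,\lambda}|\to|\lambda|^{-1/2}1_{I(\lambda)}$ in $L^2(\mathbb T)$ as $N\to\infty$.*

*Proof.* Take $\eta\in[-1/2,1/2]$. On $[0,N]$ the derivative of the phase is monotone and has modulus at most $3/4$. By van der Corput's lemma [T, Lemma 4.8], the sum equals the corresponding integral up to $O(1)$. Completing the square gives
$$|\Psi_{N,\lambda}(\eta)|=|\lambda|^{-1/2}\bigg|\int_{-\sqrt{N|\lambda|}\,\eta/\lambda}^{\sqrt{N|\lambda|}\,(1-\eta/\lambda)}e(v^2/2)\,dv\bigg|+O(N^{-1/2}).$$
The Fresnel integral is uniformly bounded over all intervals. Over $\mathbb R$ it converges to a number of modulus $1$. Apply bounded convergence. ∎

**Lemma 2.3.** *Let $a_1,\dots,a_d\in\mathbb R^m$ be nonzero and pairwise nonparallel. The vectors $\big(\prod_{j=1}^d|a_l\cdot v_j|\big)_{l=1}^d$, with $v_1,\dots,v_d\in\mathbb Q^m$, approximate every $w\in(0,\infty)^d$.*

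*Proof.* By continuity it suffices to use real $v_j$. Choose $u_j$ with $a_j\cdot u_j=0$ and $a_l\cdot u_j\neq0$ for $l\ne j$. Put
$$\Pi_l=\prod_{j\ne l}|a_l\cdot u_j|,\qquad v_j=u_j+\frac{\tau w_j}{\Pi_j|a_j|^2}\,a_j .$$
Then $\prod_j|a_l\cdot v_j|=\tau w_l(1+O(\tau))$ as $\tau\downarrow0$. Divide $v_1$ by $\tau$. ∎

## 3. Realizing an averaged spectrum by one sequence

Let $m\ge2$. A vector in $\mathbb Z^m$ is *primitive* if its coordinates have greatest common divisor $1$. Two primitive vectors are parallel only if they agree up to sign.

For primitive $a$ and $p\in L^1(\mathbb T^m)$, let $\pi_ap$ be the density of the image of $p(\theta)\,d\theta$ under $\theta\mapsto a\cdot\theta$. In coordinates given by a matrix in $GL_m(\mathbb Z)$ with first row $a$, this is integration over the last $m-1$ variables. So $\pi_a$ is a positive $L^1$ contraction that preserves integrals and continuity. Also $\pi_{-a}p(\xi)=\pi_ap(-\xi)$.

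**Theorem 3.1.** *Let $f(y)=\sum_{a\in S}\hat f(a)e(a\cdot y)$ be a nonzero real trigonometric polynomial on $\mathbb T^m$, where $S=-S$ consists of primitive vectors. Let $O\subset\mathbb T^m$ be open, let $p$ be a probability density vanishing outside $O$, and put*
$$\varphi=\sum_{a\in S}|\hat f(a)|^2\,\pi_ap .$$
*For every $\delta>0$ there are integers $B,d\ge1$ such that, for all large $N$ and $L=BN^d$, there are points $y(0),\dots,y(L-1)\in\mathbb T^m$ with these properties:*

- *(i) $y(k+1)-y(k)\in O$ whenever $N\nmid k+1$;*
- *(ii) for every $x\in\mathbb T^m$,*
$$\int_{\mathbb T}\bigg|\frac1L\Big|\sum_{k=0}^{L-1}f(x+y(k))e(-k\xi)\Big|^2-\varphi(\xi)\bigg|\,d\xi<\delta .$$

Here $\varphi$ is the average, with weight $p(\theta)$, of the spectral measure of $f$ under rotation by $\theta$. The sequence will consist of $B$ blocks. We arrange that all pairs (block, Fourier mode) occupy essentially disjoint sets of frequencies, so that they do not interfere.

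*Proof.* Put $c_a=|\hat f(a)|^2=c_{-a}$. We may assume that all $c_a>0$, that $\sum c_a=1$, and that $\delta<1$. By $L^1$ approximation we may assume that $p$ is continuous with compact support in $O$. Then $\varphi$ is continuous and even, and $\int\varphi=1$. It suffices to obtain (ii) with $11\delta$ in place of $\delta$. Let $S^+$ contain one vector from each pair $\pm a$ in $S$, and put $d=|S^+|$.

**Step 1: heights and boxes.** Use a fine partition of unity to write $p=\sum_ip_i$, a finite sum of nonzero continuous functions $p_i\ge0$. Make the supports so small that each set $a\cdot\operatorname{supp}p_i$ lies in the interior of a closed arc $J_{i,a}$ on which $\varphi$ oscillates by less than $\delta$. Take $J_{i,-a}=-J_{i,a}$.

For each $i$, apply Lemma 2.3 to $S^+$ with targets $c_a/(\max_{J_{i,a}}\varphi+\delta/2)$. Multiply all the resulting vectors by a common denominator $D$, and put $\rho=D^{-d}$. This gives $v_{i1},\dots,v_{id}\in\mathbb Z^m$ such that the numbers
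$$V_{i,a}=\prod_{j=1}^d|a\cdot v_{ij}|\ge1,\qquad A_{i,a}=\frac{c_a}{\rho V_{i,a}}$$
satisfy, for all $i$ and all $a\in S$,
$$\varphi<A_{i,a}<\varphi+2\delta\quad\text{on }J_{i,a}.\tag{1}$$
Define the box $R_{i,a}=\prod_jI(a\cdot v_{ij})\subset\mathbb R^d$. It has volume $V_{i,a}$, and $R_{i,-a}=-R_{i,a}$.

The function $\pi_ap_i$ vanishes outside $J_{i,a}$, and $\sum_{i,a}c_a\pi_ap_i=\varphi$. So (1) gives $\sum_{i,a}\rho V_{i,a}\,\pi_ap_i<1$ everywhere. By compactness there is $\kappa>0$ such that the functions $w_{i,a}=\pi_ap_i+\kappa$ satisfy
$$\sum_i\sum_{a\in S}\rho V_{i,a}\,w_{i,a}(\xi)\le1\qquad(\xi\in\mathbb T).\tag{2}$$

**Step 2: packing the boxes.** Let $q$ be a large prime. In this step, asymptotic notation refers to $q\to\infty$ with all the above data fixed. Put $G=(\mathbb Z/q\mathbb Z)^d$, regarded as a subset of $(\mathbb R/q\mathbb Z)^d$. Let $\Theta$ be the set of tuples $\theta=(\theta_1,\dots,\theta_d)$ with $\theta_j\in(\mathbb Z/q\mathbb Z)^m$. Write
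$$a\cdot\theta=(a\cdot\theta_1,\dots,a\cdot\theta_d)\in G.$$
For large $q$, any two distinct vectors of $S^+$ are linearly independent modulo $q$.

**Claim.** *There is a set $\mathcal B$ of at least $(1-o(1))\rho q^d$ pairs $(i,\theta)$, each with $p_i(\theta_1/q)>0$, such that the boxes*
$$a\cdot\theta+R_{i,a}\qquad\big((i,\theta)\in\mathcal B,\ a\in S\big)$$
*are pairwise disjoint in $(\mathbb R/q\mathbb Z)^d$.*

We first lay down disjoint boxes at random, and then select among them by a matching.

Put $\ell=\lfloor\sqrt q\rfloor$. Consider the open cubes $Q$ of side $\ell$, with vertices in $\ell\mathbb Z^d$, that lie in $(0,q/2)\times(0,q)^{d-1}$. These cubes and their negatives are disjoint and cover all but a fraction $o(1)$ of the torus. Let $q\xi_Q$ be the first coordinate of the centre of $Q$. Do the following independently for each $Q$.

- Give $Q$ the label $(i,a)$ with probability $\rho V_{i,a}w_{i,a}(\xi_Q)$, and no label with the remaining probability. This is possible by (2).
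- If the label is $(i,a)$, choose uniformly one of the $V_{i,a}$ cosets of $\prod_j(a\cdot v_{ij})\mathbb Z$ in $\mathbb Z^d$.
- For each $u$ in that coset with $u+R_{i,a}\subset Q$, put $u$ into a set $U_{i,a}\subset G$, and put $-u$ into $U_{i,-a}$.

Then $U_{i,-a}=-U_{i,a}$. The boxes $u+R_{i,a}$, indexed by all triples $(i,a,u)$ with $u\in U_{i,a}$, are pairwise disjoint. Define
$$Z_{i,a}(u)=\frac{1_{U_{i,a}}(u)}{\rho\,w_{i,a}(u_1/q)}\in\Big[0,\frac1{\rho\kappa}\Big].$$

Call $u\in G$ *interior* if it lies in a cube $\pm Q$ at distance more than $\max|a\cdot v_{ij}|$ from its boundary. All but $o(|G|)$ points are interior. For such a point,
$$\mathbb P(u\in U_{i,a})=\rho\,w_{i,a}(\pm\xi_Q),$$
so $\mathbb EZ_{i,a}(u)=1+o(1)$ uniformly. Moreover $Z_{i,a}(u)$ depends only on the choices made for $Q$. If two points lie in the same set $Q\cup(-Q)$, then their sum or their difference is within $\ell$ of $0$ in each coordinate. This proves the following statement.

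$(*)$ *Consider a bounded number of random points of $G$, independent of the labels and cosets. Suppose that each point, and the sum and the difference of any two of them, is uniformly distributed. Then, with probability $1-o(1)$, the points are such that the variables $Z$ attached to them (one per point) are independent and have means $1+o(1)$.*

Fix $i$. Form a hypergraph on $S^+\times G$ in which each $\theta\in\Theta$ contributes the edge $\{(a,a\cdot\theta):a\in S^+\}$ with weight
$$t_i(\theta)=\rho\,|G|^{1-m}\,p_i(\theta_1/q)\prod_{a\in S^+}Z_{i,a}(a\cdot\theta).$$
Weights of coinciding edges are added, and edges of weight zero are omitted. We estimate the total weight and the loads.

*Total weight.* For uniform $\theta$, the points $a\cdot\theta$, $a\in S^+$, satisfy the hypothesis of $(*)$. Since $|\Theta|=|G|^m$,
$$\mathbb E\sum_\theta t_i(\theta)=\rho|G|\Big(\int p_i+o(1)\Big).\tag{3}$$

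*Pair loads.* Two distinct vertices lie together in the edges of at most $|G|^{m-2}$ tuples $\theta$. So all pair loads are $O(1/|G|)$.

*Vertex loads.* The load of $(a,u)$ equals $1_{U_{i,a}}(u)D_a(u)/w_{i,a}(u_1/q)$, where
$$D_a(u)=|G|^{1-m}\sum_{\theta:\,a\cdot\theta=u}p_i(\theta_1/q)\,\Pi(\theta),\qquad\Pi(\theta)=\prod_{b\in S^+\setminus\{a\}}Z_{i,b}(b\cdot\theta).$$
In particular all vertex loads are $O(1)$. Let $\bar D_a(u)$ be the same average with $\Pi$ replaced by $1$. It is a Riemann sum, and $\bar D_a(u)=\pi_ap_i(u_1/q)+o(1)$ uniformly in $u$.

Choose $u\in G$ uniformly, and then choose $\theta,\theta'$ independently and uniformly subject to $a\cdot\theta=a\cdot\theta'=u$. Each of $\theta,\theta'$ is uniform on $\Theta$. For $b,b'\in S^+\setminus\{a\}$, the points $b\cdot\theta$ and $b'\cdot\theta'$ are independent and uniform, even given $u$. Hence $(*)$ applies to the $2d-2$ points $b\cdot\theta$, $b\cdot\theta'$. It follows that
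$$\mathbb E\frac1{|G|}\sum_u\big(D_a(u)-\bar D_a(u)\big)^2=\mathbb E\Big[p_i(\theta_1/q)\,p_i(\theta_1'/q)\,(\Pi(\theta)-1)(\Pi(\theta')-1)\Big]=o(1).$$

The load of $(a,u)$ can exceed $1$ only if $D_a(u)>\pi_ap_i(u_1/q)+\kappa$. By Chebyshev's inequality, the expected number of vertices with load above $1$ is $o(|G|)$. Deleting all edges through them costs expected weight $o(|G|)$ and leaves a fractional matching.

Sum (3) over $i$. For some outcome of the random choices, these fractional matchings have combined weight at least $(1-o(1))\rho|G|$. Apply Theorem 2.1 to each of them. For each edge of the $i$-th matching, choose one $\theta$ that gives this edge and has $t_i(\theta)>0$, and put $(i,\theta)$ into $\mathcal B$.

For fixed $i$ and $a\in S^+$, the points $a\cdot\theta$ with $(i,\theta)\in\mathcal B$ are distinct elements of $U_{i,a}$. By negation the same holds for $-a$. This proves the Claim.

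**Step 3: the sequence.** Fix $q$ so large that $B:=|\mathcal B|\ge\rho q^d/(1+\delta)$, that all $|a\cdot v_{ij}|\le q/4$, and that
$$\operatorname{supp}p_i+tv_{i1}/q\subset O,\qquad a\cdot(\operatorname{supp}p_i+tv_{i1}/q)\subset J_{i,a}\qquad(0\le t\le1)\tag{4}$$
for all $i$ and $a$. Number the elements of $\mathcal B$ by $b=0,\dots,B-1$. Write each $k\in[0,BN^d)$ as
$$k=bN^d+z_1+Nz_2+\dots+N^{d-1}z_d,\qquad0\le z_j<N.$$
If $(i,\theta)$ is the $b$-th element of $\mathcal B$, set
$$y(k)=\sum_{j=1}^d\Big(\frac{z_j\theta_j}q+\frac{z_j^2\,v_{ij}}{2Nq}\Big)\in\mathbb T^m.$$
If $N\nmid k+1$, then $y(k+1)-y(k)=\theta_1/q+\frac{2z_1+1}{2N}\,v_{i1}/q$. This lies in $O$ by (4), which proves (i).

For (ii), expand $f$ to get
$$\Phi(\xi):=L^{-1/2}\sum_kf(x+y(k))e(-k\xi)=\sum_{b=0}^{B-1}\sum_{a\in S}\Phi_{b,a}(\xi),$$
where
$$\Phi_{b,a}(\xi)=B^{-1/2}\hat f(a)\,e(a\cdot x-bN^d\xi)\prod_{j=1}^d\Psi_{N,\,a\cdot v_{ij}/q}\Big(N^{j-1}\xi-\frac{a\cdot\theta_j}q\Big).$$
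Parseval's identity gives $\|\Phi_{b,a}\|_2^2=c_a/B$. Define
$$\Omega_{b,a}=\{\xi\in\mathbb T:\ (q\xi,qN\xi,\dots,qN^{d-1}\xi)\in a\cdot\theta+R_{i,a}\}.$$
These sets are pairwise disjoint by the Claim. By (4), the first coordinate forces $\Omega_{b,a}\subset J_{i,a}$.

Each map $\xi\mapsto N^{j-1}\xi$ preserves Lebesgue measure. So we may apply Lemma 2.2 to the $d$ uniformly bounded factors one at a time. As $N\to\infty$, this gives
$$\Big\|\,|\Phi_{b,a}|-(A_{i,a}\,\rho q^d/B)^{1/2}\,1_{\Omega_{b,a}}\Big\|_2\to0.$$
Let $\widetilde\Phi_{b,a}$ have the argument of $\Phi_{b,a}$ and the modulus $(A_{i,a}\rho q^d/B)^{1/2}1_{\Omega_{b,a}}$. Put $\widetilde\Phi=\sum_{b,a}\widetilde\Phi_{b,a}$. The number of terms does not depend on $N$, so $\|\Phi-\widetilde\Phi\|_2\to0$ uniformly in $x$. By disjointness and (1),
$$|\widetilde\Phi|^2\le(1+\delta)(\varphi+2\delta),\qquad\int|\widetilde\Phi|^2\to\sum_{b,a}\frac{c_a}B=1=\int\varphi .$$
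Hence
$$\int\big||\widetilde\Phi|^2-\varphi\big|=2\int\big(|\widetilde\Phi|^2-\varphi\big)_++o(1)\le10\delta+o(1).$$
The same bound follows for $\Phi$. ∎

## 4. Moving the averaged spectrum into $E$

**Lemma 4.1.** *Let $E\subset\mathbb T$ be symmetric and essentially dense. Let $S=-S\subset\mathbb Z^m$ be a finite set of primitive vectors, where $m\ge2$. Let $p$ be a probability density on $\mathbb T^m$ vanishing outside an open set $O$. For every $\delta>0$ there is a probability density $p^*$ vanishing outside $O$ such that, for all $a\in S$,*
$$\pi_ap^*=0\ \text{ a.e. outside }E,\qquad\int_E(\pi_ap-\pi_ap^*)_+<\delta.$$

*Proof.* We may assume that $p$ is continuous. On each arc $J=[j/n,(j+1)/n)$, define
$$\psi_n=\frac{\operatorname{Leb}(J)}{\operatorname{Leb}(E\cap J)}\,1_E .$$
Each $\psi_n$ is bounded, vanishes outside $E$, and is at least $1$ on $E$. It has mean $1$ on each $J$. Hence $\hat\psi_n(l)\to0$ as $n\to\infty$, for every $l\ne0$.

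Let $a$ be primitive, and let $b,b_1,\dots,b_s$ be primitive vectors not parallel to $a$. Let $r(\theta)=r_0(\theta)\prod_j\chi_j(b_j\cdot\theta)$, with $r_0$ continuous and the $\chi_j$ bounded and measurable. We claim that
$$\big\|\pi_b\big[r(\theta)\,(\psi_n(a\cdot\theta)-1)\big]\big\|_1\to0.\tag{5}$$

First suppose $r(\theta)=e(k\cdot\theta)$. The $l$-th Fourier coefficient of the function in (5) is $\hat\psi_n(l')$ if $lb-k=l'a$ for some integer $l'\neq0$, and is zero otherwise. There is at most one such pair $(l,l')$, so (5) holds.

Since $\|\psi_n-1\|_1\le2$, uniform approximation gives (5) for continuous $r$.

In general, replace each $\chi_j$ by a continuous $\tilde\chi_j$ that is close to it in $L^1$ and obeys the same bound. Under Haar measure, $a\cdot\theta$ and $b_j\cdot\theta$ are independent and uniform. So the resulting error in (5) is $O(\sum_j\|\chi_j-\tilde\chi_j\|_1)$, uniformly in $n$. This proves (5).

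Now let $a_1,\dots,a_d$ represent the pairs $\pm a$ in $S$, and fix a small $\eta>0$. Put $p^{(0)}=p$ and
$$p^{(j)}(\theta)=p^{(j-1)}(\theta)\,\psi_{n_j}(a_j\cdot\theta).$$
By (5), we can choose $n_1,\dots,n_d$ successively so that
$$\Big|\int p^{(j)}-\int p^{(j-1)}\Big|<\eta,\qquad\|\pi_{a_l}p^{(j)}-\pi_{a_l}p^{(j-1)}\|_1<\eta\quad(l\ne j).$$
For $l=j$ we have $\pi_{a_j}p^{(j)}=\psi_{n_j}\pi_{a_j}p^{(j-1)}$, which is at least $\pi_{a_j}p^{(j-1)}$ on $E$. Therefore
$$\int_E\big(\pi_{a_l}p-\pi_{a_l}p^{(d)}\big)_+\le d\eta\qquad(1\le l\le d).$$
Also $p^{(d)}(\theta)=0$ unless $a_l\cdot\theta\in E$ for every $l$. Put $p^*=p^{(d)}/\int p^{(d)}$, so that $\|p^*-p^{(d)}\|_1\le d\eta$. For small $\eta$ this gives the conclusion for each $a_l$. Symmetry of $E$ gives it for $-a_l$. ∎

## 5. Proof of Theorem C

**Step 1: circle rotations are flat on average.** Let $K(t)=(\sin\pi t/\pi t)^2$. We have $\sum_{t\in\xi+\mathbb Z}K(t)=1$, with uniform convergence in $\xi$. Choose $R\ge1$ so that the terms with $|t|\le R$ always sum to at least $1-\varepsilon/2$. Then choose $0<\beta<\varepsilon/3$ such that
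$$uK(ut)\ge K(t)-\frac{\varepsilon}{4(2R+1)}\qquad(|t|\le R,\ 1-2\beta\le u\le1).$$

Put $H=(1+3\beta)h$. Let $\chi$ be the indicator of $[0,1/H)\subset\mathbb T$, so that $|\hat\chi(n)|^2=H^{-2}K(n/H)$. Let $\tau$ be uniform on $\Lambda=[(1+\beta)h,(1+2\beta)h]$. For $n\neq0$, let $\omega_n$ be the density of $n/\tau\bmod1$. Set
$$\varphi_0=\sum_{n\ne0}|\hat\chi(n)|^2\,\omega_n.$$
As a real random variable, $n/\tau$ has density $1_\Lambda(n/t)\,\dfrac{n/t}{\beta h|t|}$ at $t$. Therefore
$$H\varphi_0(\xi)\ge\sum_{\substack{t\in\xi+\mathbb Z\\|t|\le R}}\frac1{\beta h|t|}\sum_{n:\,n/t\in\Lambda}\frac n{tH}\,K\Big(\frac n{tH}\,t\Big).$$
In the inner sum $n/(tH)\in[1-2\beta,1]$, and there are at least $\beta h|t|-1$ terms. For $\xi\in W$ we have $|t|\ge\varepsilon$. So, if $h\ge h_*(\varepsilon):=4/(\beta\varepsilon^2)$,
$$H\varphi_0\ge\Big(1-\frac1{\beta h\varepsilon}\Big)\Big(1-\frac{3\varepsilon}4\Big)\ge1-\varepsilon\quad\text{a.e. on }W.\tag{6}$$

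Fix such an $h$, noting that $H>3$. Let $\eta>0$ be small. Implied constants in $O(\eta)$ below depend only on $h$ and $\varepsilon$.

**Step 2: making the frequencies primitive.** Choose $n_0$ with $\sum_{|n|>n_0}|\hat\chi(n)|^2<\eta^2/2$. For $y\in\mathbb T$, let $\zeta(y)=\kappa\cos2\pi y$, and let $\gamma_n(l)$ be the $l$-th Fourier coefficient of $e(n\zeta)$. Since $\gamma_n(1)=\pi in\kappa+O(n^2\kappa^2)$, we can fix $\kappa>0$ such that $\gamma_n(1)\ne0$ for $0<|n|\le n_0$.

On $\mathbb T^m$ define
$$Y(y)=y_1+\zeta(y_2)+\dots+\zeta(y_m)\in\mathbb T,\qquad F=\chi\circ Y.$$
Then
$$\hat F(a)=\hat\chi(a_1)\prod_{j=2}^m\gamma_{a_1}(a_j).$$
The vectors with $a_1=n$ contribute $|\hat\chi(n)|^2$ to $\|F\|_2^2$. For $n=0$, only $a=0$ contributes. A vector with an entry equal to $1$ is primitive. So for $n\ne0$, the nonprimitive vectors carry at most the fraction $(1-|\gamma_n(1)|^2)^{m-1}$ of this contribution.

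Thus, for large $m$, there is a finite symmetric set $S$ of primitive vectors, all with $a_1\ne0$, such that $f=\sum_{a\in S}\hat F(a)e(a\cdot y)$ satisfies
$$\|F-1/H-f\|_2<\eta.\tag{7}$$

Let $O$ be the set of $\theta\in\mathbb T^m$ such that $Y(y+\theta)-Y(y)$ lies in the arc $(1/H,1/h)$ for every $y$. It is open by compactness. It contains $(1/\tau,0,\dots,0)$ for every $\tau\in\Lambda$.

Let $p$ be the density of $(1/\tau,\theta_2,\dots,\theta_m)$, where the coordinates are independent and $\theta_2,\dots,\theta_m$ are uniform on $[-\nu,\nu]$. For small $\nu$, the density $p$ vanishes outside $O$. As $\nu\to0$, we have $\pi_ap\to\omega_{a_1}$ in $L^1$ for each $a\in S$. By (7),
$$\Big\|\varphi_0-\sum_{a\in S}|\hat F(a)|^2\omega_{a_1}\Big\|_1<\eta^2.$$
Fix a small $\nu$ and apply Lemma 4.1. We obtain a probability density $p^*$ vanishing outside $O$ such that $\varphi=\sum_{a\in S}|\hat F(a)|^2\pi_ap^*$ satisfies
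$$\varphi=0\ \text{ a.e. outside }E,\qquad\int_E(\varphi_0-\varphi)_+<\eta,\qquad\int\varphi=\frac1H-\frac1{H^2}+O(\eta).\tag{8}$$

**Step 3: the set $C$.** Apply Theorem 3.1 to $f$, $O$ and $p^*$ with tolerance $\eta$. This gives a sequence $y(k)$ of length $L=BN^d$, with $N$ as large as we like. By (7) and averaging over $x$, there is $x\in\mathbb T^m$ such that
$$\frac1L\sum_k\big|(F-1/H-f)(x+y(k))\big|^2<\eta^2.$$
Put
$$C'=\{0\le k<L:F(x+y(k))=1\},\qquad\Phi(\xi)=L^{-1/2}\sum_{k=0}^{L-1}\Big(1_{C'}(k)-\frac1H\Big)e(-k\xi).$$
Parseval's identity and Theorem 3.1(ii) give
$$\big\||\Phi|^2-\varphi\big\|_1=O(\eta).\tag{9}$$
On the other hand, $\int|\Phi|^2=(1-2/H)\,|C'|/L+1/H^2$. Comparing with (8) gives
$$|C'|/L=1/H+O(\eta).$$

Call the intervals $[jN,(j+1)N)$ *rows*. Suppose that $k\in C'$, and that $k<k'<k+h$ with $k'$ in the same row. Then $Y(x+y(k'))$ is obtained from a point of $[0,1/H)$ by adding between $1$ and $h-1$ numbers from $(1/H,1/h)$. It therefore lies in $(1/H,1)$, so $k'\notin C'$.

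Obtain $C$ from $C'$ by deleting each $k$ for which $[k,k+h)$ leaves the row of $k$. At most one point per row is deleted, so $|C'\setminus C|\le L/N$. The intervals $[c,c+h)$, $c\in C$, are disjoint subsets of $[0,L)$. For large $N$,
$$\frac{h|C|}L=\frac1{1+3\beta}+O(\eta).$$
This exceeds $1-\varepsilon$ when $\eta$ is small, which proves (a).

On $W$ we have $|\sum_{k<L}e(-k\xi)|\le1/(2\varepsilon)$. Together with the bound on $|C'\setminus C|$, this shows that $(|C|/L)^{1/2}P_C-\Phi\to0$ in $L^2(W)$ as $N\to\infty$. By (9), for large $N$,
$$\int_W\big||P_C|^2-H\varphi\big|=O(\eta).$$
By (6) and (8), the integrals in (b) and (c) are therefore $O(\eta)$. Take $\eta$ small enough. ∎

## 6. Proof of Theorem B

### The rank-one construction

Let $dx$ be counting measure on $\mathbb Z$ or Lebesgue measure on $\mathbb R$. Suppose we are given $F_n=[0,h_n)\cap\Gamma$ and finite sets $C_n\subset\Gamma$ with $|C_n|\ge2$. Suppose that the sets $F_{n-1}+c$, $c\in C_n$, are disjoint subsets of $F_n$. Put $r_0=1$ and $r_n=|C_1|\cdots|C_n|$.

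Equip $X_n=F_n\times C_{n+1}\times C_{n+2}\times\cdots$ with the product of $r_n^{-1}dx$ and the uniform probabilities. The maps
$$(x,c_{n+1},c_{n+2},\dots)\mapsto(x+c_{n+1},c_{n+2},\dots)$$
are measure preserving embeddings $X_n\to X_{n+1}$. Let $(X,\mu)$ be the union, so that $\mu(X)=\lim h_n/r_n$.

The map $T_t$ adds $t$ to the first coordinate in $X_n$, for $n$ large enough that the result stays in $F_n$. The part of $X_n$ where the result leaves $F_n$ has measure at most $|t|/r_n$, so $T_t$ is defined a.e. This is the usual rank-one transformation or flow. It is ergodic and conservative (see [F] and [D1, §1] for the discrete case, and [P] for flows).

Put $s_n=1$ if $\Gamma=\mathbb Z$, and $s_n=2^{-n}$ if $\Gamma=\mathbb R$. We will have $h_n\in s_n\mathbb Z$ and $C_n\subset s_n\mathbb Z$. Let $\iota_k$ be the indicator of $[0,s_k)\cap\Gamma$. Let $u_k\in L^2(X)$ equal $\iota_k$ of the first coordinate on $X_k$, and zero elsewhere. Let $\sigma_k$ be its spectral measure.

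The cyclic space $\mathcal H_k$ of $u_k$ contains the indicators of all the slices of $X_k$ over intervals $[js_k,(j+1)s_k)$. So these spaces increase and have dense union. By Wiener's lemma, $\mathcal H_{k+1}\ominus\mathcal H_k$ is cyclic, with spectral type singular to that of $\mathcal H_k$. Hence the spectrum is simple, and the maximal spectral type is that of $\sum_k2^{-k}\sigma_k$.

By ergodicity, the eigenspace at $0\in\widehat\Gamma$ consists of the constants if $\mu(X)<\infty$, and is trivial otherwise. It therefore suffices to arrange that
$$\sigma_k\ \text{is equivalent to}\ 1_E\,d\xi\ \text{ on }\widehat\Gamma\setminus\{0\},\quad\text{for every }k.\tag{10}$$

On $X_n$, $n\ge k$, the function $u_k$ is the indicator of $([0,s_k)\cap\Gamma)+C_{k+1}+\dots+C_n$ in the first coordinate. Put
$$g_{k,n}=|\hat\iota_k|^2\prod_{j=k+1}^n|P_{C_j}|^2.$$
Plancherel's theorem gives
$$\langle u_k\circ T_t,u_k\rangle=r_k^{-1}\int e(t\xi)\,g_{k,n}(\xi)\,d\xi+O(|t|/r_n).$$
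So $g_{k,n}\,d\xi\to r_k\sigma_k$ weakly as $n\to\infty$. We also have
$$\int g_{k,n}=s_k\le1,\qquad0\le g_{k,n}\le r_n.\tag{11}$$

### Choice of parameters

For $n\ge1$ put $\varepsilon_n=4^{-n-1}$ and
$$W_n=\{\xi\in\widehat\Gamma:\ \varepsilon_n\le s_n|\xi|\le1/2\}.$$
These compact sets increase, and their interiors cover $\widehat\Gamma\setminus\{0\}$. The set $E_n=\{s_n\xi:\xi\in E,\ s_n|\xi|\le1/2\}$, regarded as a subset of $\mathbb T$, is symmetric and essentially dense.

Start with an integer $h_0\ge h_*(\varepsilon_1)$. At stage $n$, apply Theorem C to $E_n$ with
$$\varepsilon=\varepsilon_n,\qquad h=h_{n-1}/s_n,\qquad\delta=s_n\varepsilon_n/r_{n-1}.$$
Choose $L\ge h_*(\varepsilon_{n+1})$, large enough that $|C|\ge2$. Put $C_n=s_nC$.

To obtain a finite measure, put $h_n=s_nL$. Then (a) gives $\mu(X_n)\le\mu(X_{n-1})/(1-\varepsilon_n)$, so $\mu(X)<\infty$ and we normalize at the end. To obtain an infinite measure, put $h_n=2s_nL$, so that $\mu(X_n)\ge2\mu(X_{n-1})$. In both cases $h_n/s_{n+1}$ is an integer at least $h_*(\varepsilon_{n+1})$, so the induction continues.

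Since $P_{C_n}(\xi)=P_C(s_n\xi)$, properties (b) and (c) give
$$\int_{W_n\setminus E}|P_{C_n}|^2\le\frac{\varepsilon_n}{r_{n-1}},\qquad\int_{W_n\cap E}\big(1-\varepsilon_n-|P_{C_n}|^2\big)_+\le\frac{\varepsilon_n}{r_{n-1}}.\tag{12}$$

### Convergence of the Riesz products

Fix $k$ and $l$. Write $g_n=g_{k,n}$ and $W=W_l$, and let $n>\max(k,l)$. Since $g_n=g_{n-1}|P_{C_n}|^2$, the estimates (11) and (12) give
$$\int_{W\setminus E}g_n\le\varepsilon_n,\qquad\int_{W\cap E}(g_{n-1}-g_n)_+\le2\varepsilon_n.$$
We have $|g_n-g_{n-1}|=(g_n-g_{n-1})+2(g_{n-1}-g_n)_+$. The integrals of the first term telescope and stay bounded by (11). Hence
$$\sum_n\int_{W\cap E}|g_n-g_{n-1}|<\infty.$$
Thus $g_n$ converges in $L^1(W)$ and a.e. on $W$ to a function $g$ that vanishes outside $E$. In the interior of $W$, the weak limit $r_k\sigma_k$ therefore equals $g\,d\xi$.

It remains to show that $g>0$ a.e. on $W\cap E$. By (12),
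$$\sum_n\int_{W\cap E}\big(1-|P_{C_n}|^2\big)_+<\infty.$$
So $\sum_n(1-|P_{C_n}|^2)_+<\infty$ a.e. on $W\cap E$. The functions $\hat\iota_k$ and $P_{C_n}$ are nonzero a.e. Consequently
$$g\ge|\hat\iota_k|^2\prod_{n>k}\min\big(1,|P_{C_n}|^2\big)>0\quad\text{a.e. on }W\cap E.$$
Since $l$ was arbitrary, (10) follows. ∎

## 7. Proof of Theorem A

**Necessity.** This direction is classical [KL, §3]. The operator $U_T$ commutes with complex conjugation, so $M$ is even. Since $T$ is mixing and $L^2_0\ne0$, it is aperiodic. By Rokhlin's lemma it has towers $A,TA,\dots,T^{n-1}A$ of every height. The functions $\sum_{j<n}e(j\xi)1_{T^jA}$, once normalized, are approximate eigenfunctions with eigenvalue $e(\xi)$. So the spectrum of $U_T$ on $L^2_0$ contains $e(\xi)$ for every $\xi\ne0$, and hence is the whole circle. This means that $\{M\ge1\}$ is essentially dense.

**Sufficiency.** Let $D=\{M\ge1\}\cap(0,1/2)$. We first partition $D$ into sets $D_n$, $n\in\mathbb Z$, each essentially dense in $(0,1/2)$.

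Enumerate the pairs $(n,J)$, where $n\in\mathbb Z$ and $J\subset(0,1/2)$ is an open interval with rational endpoints. For each pair in turn, choose a nowhere dense compact subset of $D\cap J$ of positive measure, disjoint from the earlier choices, and put it into $D_n$. This is possible because the finitely many earlier choices miss a subinterval of $J$, in which $D$ has positive measure. Put the rest of $D$ into $D_0$.

Define
$$E^+=\bigcup_{n\in\mathbb Z}\{\xi+n+j:\ \xi\in D_n,\ j\in\mathbb Z,\ 0\le j<M(\xi)\},\qquad E=E^+\cup(-E^+)\subset\mathbb R.$$
The set $E$ is measurable and symmetric. It is essentially dense because it contains $\pm(D_n+n)$ for every $n$. Since $M$ is even, for a.e. $\xi$ the set $\{l\in\mathbb Z:\xi+l\in E\}$ consists of exactly $M(\xi)$ consecutive integers.

Theorem B gives a probability preserving flow $(T_t)$ whose Koopman representation on $L_0^2$ is multiplication by $e(t\xi)$ on $L^2(E)$. Decompose
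$$L^2(E)=\bigoplus_{l\in\mathbb Z}L^2\big(E\cap[l,l+1)\big).$$
This shows that the time-one map $T_1$ has absolutely continuous spectrum with multiplicity function $\#\{l:\xi+l\in E\}=M(\xi)$.

Finally suppose that $k=\operatorname{ess\,sup}M<\infty$. The set $E'=\{x/k\bmod1:x\in E\}\subset\mathbb T$ is symmetric and essentially dense. Any run of at most $k$ consecutive integers has distinct residues modulo $k$. Hence
$$\#\{\eta\in E':k\eta=\xi\}=M(\xi)\quad\text{for a.e. }\xi\in\mathbb T.$$
Let $R$ be the probability preserving rank-one transformation that Theorem B provides for $E'$. Then $T=R^k$ has absolutely continuous spectrum with multiplicity function $M$. Each tower for $R$ splits into $k$ towers for $R^k$, so $T$ has rank at most $k$. The maximal spectral multiplicity never exceeds the rank (Chacon; see [F]), so the rank is exactly $k$. ∎
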